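\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\unc}{unc}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\gap}{gap}

\title{\bfseries Distributed Edge Colouring with \boldmath$2\Delta-1$ Colours\\ in Sublogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $(2\Delta-1)$-edge colouring in the LOCAL model, one of the four classical symmetry-breaking problems. We introduce \emph{Layered Recolouring} and obtain a deterministic algorithm that solves the problem on every $n$-vertex graph in $O(\sqrt{\log n}\,\log^* n)$ rounds. To our knowledge, this is the first sublogarithmic deterministic bound for any of the four problems on general graphs. It separates edge colouring from maximal matching and maximal independent set, which need $\Omega(\log n/\log\log n)$ rounds. In terms of the maximum degree we obtain $O(\log\Delta\log^*\Delta+\log^* n)$ rounds, where the best published bound is $O(\log^{12}\Delta+\log^* n)$. With randomness, $O(\sqrt{\log\log n}\,\log^* n)$ rounds suffice w.h.p.

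The analysis has two parts. The first is a deterministic sparsification of colour lists, which halves the uncoloured degree in $O(\log^*\Delta)$ rounds. The second is an isoperimetric inequality: in \emph{every} nearly complete edge colouring, the edges without spare colours form a sparse graph. For large degrees the method also saves colours. For $\log^8 n\le\Delta\le 2^{\sqrt{\log n}}$ it uses $2\Delta-2$ colours in $O(\log_\Delta n\cdot\log^* n)$ rounds, which is optimal up to the factor $\log^* n$.
\end{abstract}

\section{Introduction}

Four problems have shaped the theory of distributed symmetry breaking: maximal independent set (MIS), maximal matching, $(\Delta+1)$-vertex colouring and $(2\Delta-1)$-edge colouring. Here $\Delta$ is the maximum degree of the network. A sequential greedy algorithm solves each of them. The question is how many rounds are needed in the LOCAL model, where all vertices act at once and communicate only with their neighbours.

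For edge colouring, the lower bound is still the $\Omega(\log^* n)$ of Linial~\cite{linial} and Naor~\cite{naor}. The upper bounds have improved many times, and we review them in Section~\ref{sec:related}. To our knowledge, the best published deterministic bounds are $O(\log^{12}\Delta+\log^* n)$ rounds~\cite{bbko} and $\tilde O(\log^{5/3}n)$ rounds~\cite{gg}. The second bound comes from an MIS algorithm. No such algorithm can go much below $\log n$ rounds, since deterministic MIS and maximal matching both require $\Omega(\log n/\log\log n)$ rounds~\cite{bbhors}. This leaves open whether edge colouring faces the same barrier.

Our starting point is the work of Lakis, Lengler and Pittet~\cite{llp} on hyperbolic random graphs. They colour these graphs in $O((\log\log n)^2)$ rounds by scheduling batches of vertices so that every batch has spare colours when its turn comes. They also show that random colour trials on a clique $\mathcal C$ with $s=o(|\mathcal C|)$ spare colours finish in $O(\log(|\mathcal C|/s)+\log\log|\mathcal C|)$ rounds, and they ask which other graph classes can be coloured efficiently. Edge colouring is vertex colouring of a line graph, which consists of cliques with every vertex lying in two of them. We show that both the logarithmic dependence on the slack and the use of a schedule carry over to \emph{all} line graphs, even without randomness.

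\textbf{Our contribution.} We colour the edges of every graph with $2\Delta-1$ colours in $O(\sqrt{\log n}\,\log^* n)$ rounds deterministically. Hence, as a function of $n$, edge colouring is strictly easier than maximal matching and MIS for deterministic algorithms. We also reduce the dependence on $\Delta$ to almost logarithmic, and we obtain a randomised algorithm with $o(\log\log n)$ rounds.

We first explain the obstacle. An uncoloured edge always has at least one more available colour than it has uncoloured neighbours. We call any further excess its \emph{slack}. Without slack, the standard approach reduces the uncoloured degree by a constant factor per phase. This takes $\Theta(\log\Delta)$ phases, which may be $\Theta(\log n)$. Random colour choices create slack almost everywhere in one step~\cite{eps}. A deterministic algorithm cannot do this quickly, because saving even one colour takes $\Omega(\log_\Delta n)$ rounds~\cite{chlpu}. However, this lower bound weakens as $\Delta$ grows, while the number of phases increases. The two quantities meet at $\sqrt{\log n}$.

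\textbf{Our improvement.} We first make a single phase cheap. Earlier algorithms shrink the lists of available colours by splitting the colour space recursively~\cite{kuhn20,bko,bbko}. We let one endpoint of each edge cut the list into small blocks, and let the other endpoint pick a block. The blocks can be chosen so that \emph{every} combination of picks is harmless. In three rounds, this reduces the number of edges at a vertex that compete for a colour from $\lambda$ to $O(\log^5\lambda)$.

We then avoid most of the phases. After $O(\log B)$ of them, for a parameter $B$, only a $1/\mathrm{poly}(B)$ fraction of the edges at each vertex is uncoloured. An edge can lack slack only if its endpoints use almost complementary sets of colours. We prove that such edges are sparse, whatever the colouring is. Therefore every vertex is within $O(\log_B n)$ layers of some slack. \emph{Layered Recolouring} uncolours a few edges that lead towards the slack, and then completes the colouring one layer at a time. The choice $B\approx2^{\sqrt{\log n}}$ balances the two stages. Altogether, we prove the following.

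\begin{theorem}\label{thm:main}
Consider colouring the edges of an $n$-vertex graph of maximum degree $\Delta$ with $2\Delta-1$ colours in the LOCAL model.
\begin{enumerate}
\item There is a deterministic algorithm with $O(\log\Delta\log^*\Delta+\log^* n)$ rounds. It also solves $(\deg+1)$-list edge colouring for lists from a palette of size $\Delta^{O(1)}$.
\item There is a deterministic algorithm with $O(\sqrt{\log n}\,\log^* n)$ rounds.
\item There is a randomised algorithm with $O(\sqrt{\log\log n}\,\log^* n)$ rounds that succeeds w.h.p.
\end{enumerate}
\end{theorem}

For large degrees, Layered Recolouring does not need all $2\Delta-1$ colours. In a wide range of degrees it then matches the lower bound of~\cite{chlpu} up to a factor $\log^* n$.

\begin{theorem}\label{thm:fewer}
There is a constant $C$ such that, for every integer $B$ with $C\log n\le B\le\Delta^{1/7}$, an edge colouring with $2\Delta-1-\lfloor\Delta/B^6\rfloor$ colours can be computed deterministically in $O((\log B+\log_B n)\log^* n)$ rounds. In particular, for large $n$ and $\log^8 n\le\Delta\le2^{\sqrt{\log n}}$, a $(2\Delta-2)$-edge colouring can be computed in $O(\log_\Delta n\cdot\log^* n)$ rounds.
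\end{theorem}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\toprule
\textbf{Setting} & \textbf{Published bound} & \textbf{This paper}\\
\midrule
Deterministic, in $\Delta$ & $O(\log^{12}\Delta+\log^* n)$ \cite{bbko} & $O(\log\Delta\log^*\Delta+\log^* n)$\\
Deterministic, in $n$ & $\tilde O(\log^{5/3}n)$ \cite{gg} & $O(\sqrt{\log n}\,\log^* n)$\\
Randomised & $\tilde O((\log\log n)^{5/3})$ \cite{eps,gg} & $O(\sqrt{\log\log n}\,\log^* n)$\\
\bottomrule
\end{tabular}
\caption{Round complexity of $(2\Delta-1)$-edge colouring in the LOCAL model.}
\end{table}

\subsection{Formal definition of the model}

\textbf{Network.} The network is a simple graph $G=(V,E)$ with $n$ vertices and maximum degree $\Delta\ge2$. Each vertex knows $n$, $\Delta$ and its own unique identifier of $O(\log n)$ bits. In each synchronous round it may send an arbitrary message to each neighbour and perform arbitrary local computation. A randomised algorithm succeeds \emph{with high probability} (w.h.p.) if it fails with probability $O(1/n)$.

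\textbf{Edge colouring.} Two edges are \emph{adjacent} if they share an endpoint. Both endpoints of an edge must output its colour, and adjacent edges must receive different colours. In $(\deg+1)$-list edge colouring, the edge $uv$ must take its colour from a given list of $\deg(u)+\deg(v)-1$ colours, known to $u$ and $v$.

\section{Roadmap of the analysis}

The proof combines a fast routine for edges that have slack with a method for providing every edge with slack. We describe the two in turn.

\subsection{Colouring with constant slack}

Suppose that the graph has maximum degree $d$ and that every list has at least $C_0d$ colours, for a large constant $C_0$. Assume first that the graph is bipartite, with sides called \emph{tails} and \emph{heads}. We track the list size $D$ and the \emph{load} $\lambda$, an upper bound on the number of lists at a vertex that contain the same colour. If $D\ge\lambda^2$, two applications of Hall's theorem complete the colouring. We therefore want to reduce $\lambda$ to a constant while keeping the ratio $D/\lambda$ large.

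Random sublists of polylogarithmic size would achieve this. Each endpoint could derandomise that choice for its own edges, but the two endpoints must agree. We resolve this by giving them different roles. The tail partitions each list into $M$ blocks, and the head picks one block per edge so as to keep its own load small. The tail is then exposed to picks that it does not control. However, on a set $X$ of edges there are only $M^{|X|}$ combinations of picks. For random partitions, each combination overloads all edges of $X$ with probability at most $e^{-\Omega(|X|\log^2\lambda)}$. By the local lemma, there are partitions for which this never happens. The tail can then repair its load by deleting a small fraction of each block.

Each step changes $D/\lambda$ by a factor $1-O(1/\log\lambda)$, so the total loss over $O(\log^* d)$ steps is a constant. General graphs are reduced to bipartite ones by letting every vertex split the palette into two parts. The details are in Section~\ref{sec:slack}.

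\subsection{Layered Recolouring}

Let $S(u)$ be the set of colours used at $u$. The slack of an edge $uv$ is at least $|S(u)\cap S(v)|$. If almost all edges are coloured and the slack is below a threshold $\sigma$, then $S(u)$ and $S(v)$ are complementary up to $O(\sigma)$ colours. We call such an edge \emph{tight}.

A coloured tight edge has a special property. Its own colour lies in both sets, so it is one of these $O(\sigma)$ exceptions. After complementing the set at one endpoint, tight edges behave like edges of a hypercube: each joins two nearby points and has its own direction, and the directions at a vertex are distinct. A variant of the edge-isoperimetric inequality shows that every subgraph formed by tight edges has average degree $O(\sigma\log n)$.

For $\sigma=\Delta/\mathrm{poly}(B)$, repeatedly removing vertices with few tight edges therefore produces $O(\log_B n)$ layers. At every endpoint of a tight edge, most edges either are not tight or lead to an earlier layer. The vertex uncolours a few of them. We colour the tight edges from the last layer to the first, so each layer obtains its slack from edges that are still waiting. The edges that are not tight come last. A local version of Hall's theorem spreads out the uncoloured edges, so that this last group keeps its slack. The details are in Section~\ref{sec:layered}.

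\subsection{A random start}

After one random colour trial, an edge has slack $\Omega(\Delta)$ except with probability $e^{-\Omega(\Delta)}$. The tight edges are then confined to components of polylogarithmic size. Layered Recolouring depends on the size of these components rather than on $n$, which gives the randomised bound in Section~\ref{sec:random}.

\section{Discussion and open problems}

We have not determined the complexity of $(2\Delta-1)$-edge colouring, and we prove no new lower bound. The main question is whether $\Omega(\min\{\log\Delta,\sqrt{\log n}\})$ rounds are necessary for deterministic algorithms. If so, Theorem~\ref{thm:main} is tight up to a factor $\log^* n$. It would also be interesting to remove that factor.

Our algorithms send whole lists in single messages and find some objects by exhaustive local search. We do not know whether the same bounds hold in the CONGEST model with efficient computation. Finally, the isoperimetric argument needs all edges to share one palette. It fails for arbitrary lists, so we leave open whether list edge colouring can be solved in $o(\log n)$ rounds.

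\section{Further related work on distributed colouring}\label{sec:related}

\paragraph{Colouring with $2\Delta-1$ colours.} Panconesi and Rizzi~\cite{pr} gave an algorithm with $O(\Delta+\log^* n)$ rounds. The dependence on $\Delta$ was reduced to $2^{O(\sqrt{\log\Delta})}$ by Kuhn~\cite{kuhn20}, to quasi-polylogarithmic by Balliu, Kuhn and Olivetti~\cite{bko}, and to polylogarithmic by Balliu, Brandt, Kuhn and Olivetti~\cite{bbko}. The first deterministic bound polylogarithmic in $n$ is due to Fischer, Ghaffari and Kuhn~\cite{fgk}. Elkin, Pettie and Su~\cite{eps} separated edge colouring from maximal matching for \emph{randomised} algorithms. For $(\Delta+1)$-vertex colouring of general graphs, Fuchs and Kuhn~\cite{fk} recently obtained $O(\sqrt\Delta+\log^* n)$ rounds.

\paragraph{Colouring with fewer colours.} Chang, He, Li, Pettie and Uitto~\cite{chlpu} proved that $(2\Delta-2)$-edge colouring takes $\Omega(\log_\Delta n)$ rounds deterministically. Jakob, Maus and Schager~\cite{jms} reduce this problem to $(2\Delta-1)$-edge colouring in $O(\log n)$ rounds. Much smaller palettes are possible in polylogarithmic time, even in CONGEST; see for example~\cite{bmv}.

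\paragraph{Techniques we build on.} Splitting edges by pairs of indices is due to Kuhn~\cite{kuhn09}, and postponing edges with short lists follows~\cite{kuhn20,bko}. Passing to small random sublists is familiar from palette sparsification~\cite{ack}. Our splitting of the palette is in the spirit of Linial's set systems~\cite{linial} and their list version~\cite{mt}. The layers are an $H$-partition in the sense of Barenboim and Elkin~\cite{be}, and colouring layer by layer towards a source of slack is standard for $\Delta$-colouring~\cite{ghkm}. The local version of Hall's theorem is due to Brandt, Maus, Narayanan, Schager and Uitto~\cite{bmnsu}. Our isoperimetric lemma adapts the classical induction for the hypercube~\cite{hart}. The randomised part uses slack generation~\cite{eps} and shattering~\cite{beps}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation and terminology.} We write $[k]=\{1,\dots,k\}$, use $\log$ for the binary logarithm, and take $\log^*$ to be at least $1$. The graph $G^k$ joins vertices at distance at most $k$ in $G$. All partial colourings are proper. Given one, $S(u)$ is the set of colours on the edges at $u$, and $\unc(u)$ is the number of uncoloured edges at $u$. An uncoloured edge $e=uv$ has
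\[
\adj(e):=\unc(u)+\unc(v)-2
\]
uncoloured neighbours. A colour is \emph{available} for $e$ if it lies in the list of $e$ but not in $S(u)\cup S(v)$. We write $\av(e)$ for the number of available colours. Extending the colouring never increases $\av(e)$ and never decreases $\av(e)-\adj(e)$.

Every algorithm begins by computing a proper vertex colouring with $P=O(\Delta^2)$ colours in $O(\log^* n)$ rounds~\cite{linial}. We call it the \emph{initial colouring}, and we omit its cost from the lemmas.

We use three standard probabilistic facts; see~\cite{as,dp}.

\begin{lemma}[Chernoff bounds]\label{lem:chernoff}
Let $Y$ be a sum of independent indicators and let $0<\eps\le1$. If $\E[Y]\le\mu$ and $y\ge(1+\eps)\mu$, then $\Pr(Y\ge y)\le e^{-\eps^2y/8}$. Moreover, $\Pr(Y\le(1-\eps)\E[Y])\le e^{-\eps^2\E[Y]/2}$, and this also holds for negatively associated indicators.
\end{lemma}

The first bound follows from $\Pr(Y\ge\mu+t)\le\exp(-t^2/(2\mu+2t))$ with $t=y-\mu\ge\eps y/2$.

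\begin{lemma}[Lov\'asz local lemma]\label{lem:lll}
Consider finitely many events, each determined by a subset of a family of independent random variables. Write $A\sim A'$ if the two events are distinct and share a variable. If there are $w_A\in[0,1)$ with $\Pr(A)\le w_A\prod_{A'\sim A}(1-w_{A'})$ for all $A$, then with positive probability no event occurs. In particular, this holds if every event has probability at most $p$, shares variables with at most $\Lambda$ others, and $ep(\Lambda+1)\le1$.
\end{lemma}

\begin{lemma}[Counting connected sets]\label{lem:count}
In a graph of maximum degree at most $\Lambda$, where $\Lambda\ge1$, each vertex lies in at most $(e\Lambda)^k$ connected sets of size $k$.
\end{lemma}

We also need two known distributed algorithms. Their proofs are short, and we include them in Appendix~\ref{app:proofs}.

\begin{lemma}[Small degrees \cite{pr}]\label{lem:small}
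Suppose that $\unc(u)\le d$ for every vertex, and $\av(e)>\adj(e)$ for every uncoloured edge. Then the colouring can be completed deterministically in $O(d+\log^* n)$ rounds.
\end{lemma}

\begin{lemma}[Local Hall theorem \cite{bmnsu}]\label{lem:hall}
Let $B\ge2$ and $r\ge1$. Consider a bipartite multigraph in which left vertices have degree at least $Br$, right vertices have degree at most $r$, and every component has at most $m$ left vertices. A matching that covers all left vertices can be computed deterministically in $O(1+\log_B m)$ rounds.
\end{lemma}

\section{List colouring with constant slack in $O(\log^*\Delta)$ rounds}\label{sec:slack}

In this section all lists are subsets of $[Q]$, where $Q\le\Delta^K$ for a constant $K$. We treat bipartite graphs in Sections~\ref{sub:sparsify} and~\ref{sub:bipartite} and general graphs in Section~\ref{sub:general}. In Section~\ref{sub:reduction} we deduce the first item of Theorem~\ref{thm:main}.

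\subsection{Sparsifying the lists}\label{sub:sparsify}

Consider a bipartite graph whose vertices know their side. Each edge has its \emph{tail} on the first side and its \emph{head} on the second. For positive integers $D$ and $\lambda$, a \emph{$(D,\lambda)$-system} gives every edge $e$ a list $L(e)$ of exactly $D$ colours, such that at each vertex every colour lies in at most $\lambda$ of the lists.

\begin{lemma}[List sparsification]\label{lem:sparsify}
There is a constant $\lambda_0$ such that the following holds for $\lambda\ge\lambda_0$ and $\lambda\le D\le\lambda^2$. Given a $(D,\lambda)$-system, one can deterministically compute in three rounds a $(D',\lambda')$-system of sublists, where $D'$ and $\lambda'$ depend only on $D$ and $\lambda$, and
\[
\lambda'\le4\ln^5\lambda,\qquad \frac{D'}{\lambda'}\ge\Bigl(1-\frac3{\ln\lambda}\Bigr)\frac D\lambda .
\]
\end{lemma}

\begin{proof}
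Set
\[
\ell:=\ln\lambda,\qquad \eps:=1/\ell,\qquad M:=\lfloor\lambda/\ell^5\rfloor,\qquad \mu:=\lambda/M,\qquad b:=D/M .
\]
For large $\lambda_0$ we have $\ell^5\le\mu\le2\ell^5$ and $b\ge\mu$. We will achieve $D':=\lceil(1-2\eps)b\rceil$ and $\lambda':=\lfloor(1+\eps)\mu\rfloor$, which satisfy the claimed bounds.

\textbf{Round 1: the tail partitions.} Fix a tail $u$. It partitions the list of each incident edge $e$ into blocks $L_1(e),\dots,L_M(e)$. Consider a non-empty set $X$ of edges at $u$ and a vector of indices $\mathbf i=(i_e)_{e\in X}\in[M]^X$. For a colour $c$, let
\[
Y_c:=|\{e\in X:c\in L_{i_e}(e)\}| .
\]
We call $c$ \emph{crowded} if $Y_c>(1+\eps)\mu$. We call $(X,\mathbf i)$ \emph{jammed} if, for every $e\in X$, the block $L_{i_e}(e)$ contains more than $\eps b$ crowded colours. We claim that there are partitions such that
\begin{equation}\label{eq:good}
\text{every block has at least $(1-\eps)b$ colours, and no pair $(X,\mathbf i)$ is jammed.}
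\end{equation}

For every edge $e$ and every colour in $L(e)$, choose its block independently and uniformly at random. Define the \emph{overlap graph} on the edges at $u$ by joining two edges if their lists intersect. Its maximum degree is at most $D\lambda\le\lambda^3$. If $(X,\mathbf i)$ is jammed, then so is its restriction to any component of $X$ in the overlap graph. It thus suffices to consider connected sets $X$. Single edges are never jammed, because $\mu\ge1$.

Fix $X$ and $\mathbf i$. The variables $Y_c$ are independent, and each is binomial with mean at most $\lambda/M=\mu$. Let $Z_c:=Y_c$ if $c$ is crowded, and $Z_c:=0$ otherwise. With $\theta:=\eps^2/16$, Lemma~\ref{lem:chernoff} gives
\[
\E\bigl[e^{\theta Z_c}\bigr]\le1+\sum_{y>(1+\eps)\mu}e^{\theta y}e^{-2\theta y}
\le1+\frac2\theta e^{-\theta\mu}\le1+32\ell^2e^{-\ell^3/16}\le1+\frac1D .
\]
At most $D|X|$ colours occur in the lists of $X$, so $\E[\exp(\theta\sum_cZ_c)]\le e^{|X|}$. If $(X,\mathbf i)$ is jammed, then $\sum_cZ_c>\eps b|X|$. Since $\theta\eps b\ge\ell^2/16$, Markov's inequality yields
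\[
\Pr\bigl((X,\mathbf i)\text{ is jammed}\bigr)\le\exp\bigl((1-\ell^2/16)|X|\bigr).
\]

For connected $X$ with $|X|\ge2$, let $A_X$ be the event that $(X,\mathbf i)$ is jammed for some $\mathbf i$. There are $M^{|X|}\le e^{\ell|X|}$ vectors $\mathbf i$. Hence, for large $\lambda_0$,
\begin{equation}\label{eq:AX}
\Pr(A_X)\le\lambda^{-4|X|}.
\end{equation}
For $X=\{e\}$, let $A_X$ instead be the event that some block of $e$ has fewer than $(1-\eps)b$ colours. Its probability is at most $Me^{-\eps^2b/2}\le e^{\ell-\ell^3/2}$, so~\eqref{eq:AX} holds in this case too.

We apply Lemma~\ref{lem:lll} with weights $w_X:=(2\lambda^{-4})^{|X|}$. By Lemma~\ref{lem:count}, every edge $f$ satisfies
\[
\sum_{X'\ni f}w_{X'}\le\sum_{k\ge1}(2e/\lambda)^k\le\frac12 .
\]
The events $A_X$ and $A_{X'}$ share variables only if $X\cap X'\neq\emptyset$. Therefore
\[
w_X\prod_{X':\,X'\cap X\ne\emptyset}(1-w_{X'})\ge w_X\prod_{f\in X}\Bigl(1-\sum_{X'\ni f}w_{X'}\Bigr)\ge\lambda^{-4|X|}\ge\Pr(A_X).
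\]
So partitions satisfying~\eqref{eq:good} exist. The tail finds them locally and sends each to the corresponding head.

\textbf{Round 2: the head picks.} Fix a head $v$ and the partitions it has received. Suppose that it picks one block for each incident edge, independently and uniformly at random. The number of picked blocks containing a given colour is binomial with mean at most $\mu$. It exceeds $(1+\eps)\mu$ with probability at most $e^{-\ell^3/8}$. This event shares variables with the events of at most $\lambda D\le e^{3\ell}$ other colours. By Lemma~\ref{lem:lll}, there are picks for which every colour lies in at most $\lambda'$ picked blocks at $v$. The head finds such picks and sends them to the tails.

\textbf{Round 3: the tail trims.} Let $X$ be the set of all edges at the tail $u$, and let $\mathbf i$ be the indices picked by the heads. Since $(X,\mathbf i)$ is not jammed, some $e\in X$ has at most $\eps b$ crowded colours in its block. Delete these colours from the block and remove $e$ from $X$. Repeat, with crowdedness always referring to the current $X$, until $X$ is empty.

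Every block keeps at least $(1-2\eps)b$ colours, and we truncate it to exactly $D'$. For a colour $c$, consider the first removed edge that keeps $c$. At that moment $c$ was not crowded, and all edges that keep $c$ were still in $X$. Hence at most $\lambda'$ edges at $u$ keep $c$. The bound at the heads still holds, since we only deleted colours. The tail sends the new lists to the heads.
\end{proof}

\subsection{Colouring bipartite graphs}\label{sub:bipartite}

Increase $\lambda_0$ so that $\ln\lambda_0\ge12$ and $4\ln^5\lambda\le\sqrt\lambda$ for all $\lambda\ge\lambda_0$. We take $\lambda_0$ to be an integer and set $C_0:=2\lambda_0$.

\begin{lemma}[Bipartite graphs]\label{lem:bipartite}
Consider a bipartite graph of maximum degree at most $d$ whose vertices know their side. If every list has at least $C_0d$ colours, then a list edge colouring can be computed deterministically in $O(\log^* d)$ rounds.
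\end{lemma}

\begin{proof}
Truncating the lists gives a $(C_0d,d)$-system. We apply Lemma~\ref{lem:sparsify} as long as $\lambda\ge\lambda_0$ and $D<\lambda^2$. Each application at least halves $\ln\lambda$, so the terms $3/\ln\lambda$ of all applications sum to at most $6/\ln\lambda_0\le1/2$. Thus $D/\lambda\ge C_0/2=\lambda_0$ holds throughout. In particular, the hypothesis $D\ge\lambda$ is maintained, and $\lambda<\lambda_0$ implies $D\ge\lambda^2$. As $\lambda'\le4\ln^5\lambda$, we reach a system with $D\ge\lambda^2$ after $O(\log^* d)$ applications.

Now the lists of any set $X$ of edges at a tail contain at least $D|X|/\lambda\ge\lambda|X|$ distinct colours. By Hall's theorem, the tail can give its edges pairwise disjoint sublists of size $\lambda$. The sublists of any set $X$ of edges at a head contain at least $\lambda|X|/\lambda=|X|$ distinct colours. By Hall's theorem again, the head can choose distinct colours from them. The resulting colouring is proper at both sides.
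\end{proof}

\subsection{Colouring general graphs}\label{sub:general}

To obtain a bipartite graph, every vertex splits the palette into colours that it uses as a tail and colours that it uses as a head.

\begin{lemma}[Splitting the palette]\label{lem:split}
There is an integer $a_0=O(\log\Delta)$ with the following property. Suppose that some edges have lists of size at least $a_0$. In $O(1)$ rounds, every vertex $u$ can deterministically choose a function $f_u\colon[Q]\to\{0,1\}$ such that, for each of these edges $uv$, the functions $f_u$ and $f_v$ differ on at least a quarter of $L(uv)$.
\end{lemma}

\begin{proof}
Set $m:=Q+2\lceil\log P\rceil+1$ and $R:=\Delta m$. Let $a_0\ge8\ln(2e\Delta R)$; since $R=\Delta^{O(1)}$, we can take $a_0=O(\log\Delta)$. Consider a table of functions $f_{\gamma,j}\colon[Q]\to\{0,1\}$, indexed by $\gamma\in[P]$ and $j\in[R]$. For $\gamma\neq\gamma'$ and $L\subseteq[Q]$ with $|L|\ge a_0$, call the index $j$ \emph{blocked} for $(\gamma,\gamma',L)$ if there is some $j'$ such that $f_{\gamma,j}$ and $f_{\gamma',j'}$ differ on fewer than $|L|/4$ colours of $L$.

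Choose the table uniformly at random, fix $(\gamma,\gamma',L)$, and condition on all functions $f_{\gamma',j'}$. The indices $j$ are then blocked independently. By Hoeffding's inequality, each is blocked with probability at most $Re^{-|L|/8}\le1/(2e\Delta)$. So at least $m$ indices are blocked with probability at most
\[
\binom Rm(2e\Delta)^{-m}\le2^{-m}.
\]
There are at most $P^22^Q\le2^{m-1}$ triples. Hence some table has fewer than $m$ blocked indices for every triple. All vertices compute the lexicographically first such table.

Let $\gamma(u)$ be the initial colour of $u$. The at most $\Delta$ triples $(\gamma(u),\gamma(v),L(uv))$ at $u$ block fewer than $\Delta m=R$ indices in total. The vertex $u$ picks an index $j$ that is blocked for none of them and sets $f_u:=f_{\gamma(u),j}$. This works whichever indices its neighbours pick.
\end{proof}

From now on we also assume $a_0\ge16C_0$. The next lemma is the form in which we use the results of this section.

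\begin{lemma}[Threshold colouring]\label{lem:threshold}
Let $a\ge a_0$ be an integer, and let $F$ be a set of uncoloured edges with at most $3a$ edges at each vertex. In $O(\log^*\Delta)$ rounds one can deterministically extend the colouring to a subset of $F$, such that every edge $e\in F$ that remains uncoloured satisfies $\av(e)<a$. More generally, for any constant $c$ the same holds with $ca$ in place of $3a$.
\end{lemma}

\begin{proof}
Let $g:=\lfloor a/(16C_0)\rfloor\ge a/(32C_0)$. Every vertex splits its edges of $F$ into $O(1)$ numbered groups of size at most $g$. The \emph{class} of an edge is the unordered pair of the numbers of its two groups. There are $O(1)$ classes, and each has maximum degree at most $2g$. We process the classes one after another.

When a class is processed, its edges with $\av(e)\ge a$ become active and use their available colours as lists. Apply Lemma~\ref{lem:split} to the active edges. For each active edge $uv$, one of its two orientations has the property that at least $a/8$ colours $c'$ of the list satisfy $f_{\mathrm{tail}}(c')=1$ and $f_{\mathrm{head}}(c')=0$. Orient the edge in this way and keep only these colours.

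Replace every vertex by two copies, one for its outgoing and one for its incoming active edges. This gives a bipartite graph of maximum degree at most $\min\{2g,\Delta\}$, with lists of size at least $a/8\ge C_0\cdot2g$. Lemma~\ref{lem:bipartite} colours it in $O(\log^*\Delta)$ rounds. The two copies of $u$ use colours from $f_u^{-1}(1)$ and $f_u^{-1}(0)$ respectively, so the colouring is proper in $G$.

An edge of $F$ remains uncoloured only if it had $\av(e)<a$ when its class was processed, and $\av(e)$ does not increase afterwards.
\end{proof}

\subsection{Proof of the $O(\log\Delta\log^*\Delta+\log^* n)$-round bound}\label{sub:reduction}

We state the degree reduction with a deficit of $z$ colours, which we need for Theorem~\ref{thm:fewer}.

\begin{lemma}[Degree reduction]\label{lem:reduction}
Let $z\ge0$ and $a\ge\max\{a_0,z\}$ be integers. Suppose that every uncoloured edge satisfies $\adj(e)+1-z\le\av(e)<2\Delta$. Then in $O(\log(2+\Delta/a)\log^*\Delta)$ rounds one can deterministically extend the colouring so that $\unc(u)<a+z$ for every vertex $u$.
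\end{lemma}

\begin{proof}
The inequality $\adj(e)+1-z\le\av(e)$ is preserved when the colouring is extended. So every endpoint $u$ of an uncoloured edge $e$ always satisfies
\begin{equation}\label{eq:unc}
\unc(u)\le\adj(e)+1\le\av(e)+z .
\end{equation}
Let $t\ge0$ be minimal with $2^ta\ge2\Delta$, and consider $i=t,\dots,1$ in turn. Assume that all uncoloured edges have $\av(e)<2^ia$, which is true for $i=t$. By~\eqref{eq:unc}, the uncoloured graph has maximum degree at most $3\cdot2^{i-1}a$. We apply Lemma~\ref{lem:threshold} to it with threshold $2^{i-1}a$. Afterwards all uncoloured edges have $\av(e)<2^{i-1}a$. At the end they have $\av(e)<a$, and~\eqref{eq:unc} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, item 1]
The list of an edge $e$ has exactly $\adj(e)+1<2\Delta$ colours at the start. For $(2\Delta-1)$-edge colouring we may take any subset of the palette of this size. Lemma~\ref{lem:reduction} with $z=0$ and $a=a_0$ reduces the uncoloured degree to $O(\log\Delta)$ in $O(\log\Delta\log^*\Delta)$ rounds. Lemma~\ref{lem:small} completes the colouring in $O(\log\Delta+\log^* n)$ further rounds.
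\end{proof}

\section{Layered Recolouring in $O(\sqrt{\log n}\,\log^* n)$ rounds}\label{sec:layered}

From now on all edges have the same list $[q]$, where $q=2\Delta-1-z$ for an integer $z\ge0$. Given a partial colouring, we define the \emph{gap} of a coloured or uncoloured edge by
\[
\gap(uv):=|S(u)\cap S(v)|+(\Delta-\deg u)+(\Delta-\deg v).
\]
The gap is non-negative and does not decrease when the colouring is extended. Since $|S(u)|=\deg u-\unc(u)$, we have
\begin{equation}\label{eq:free}
q-|S(u)\cup S(v)|=\gap(uv)+\unc(u)+\unc(v)-1-z .
\end{equation}
For an uncoloured edge $e$, this reads
\begin{equation}\label{eq:av}
\av(e)=\gap(e)+\adj(e)+1-z .
\end{equation}

The following theorem contains both the deterministic and the randomised use of the algorithm. Its hypothesis on $\varphi_0$ holds trivially for the empty colouring and $N=n$.

\begin{theorem}[Layered Recolouring]\label{thm:layered}
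There is a constant $B_0$ such that the following holds. Let $N\ge\Delta$, $B$ and $z$ be integers with
\[
\max\{B_0,\,5\log(2N)\}\le B\le\Delta^{1/7}\qquad\text{and}\qquad 0\le z\le\Delta/B^6,
\]
and set $\sigma:=10\Delta/B^4$. Let $\varphi_0$ be a partial colouring with palette $[q]$. Suppose that the endpoints of the edges with gap less than $\sigma$ induce components of size at most $N$ in $G^2$. Then an edge colouring of $G$ with palette $[q]$ can be computed deterministically in $O((\log B+\log_BN)\log^*\Delta)$ rounds.
\end{theorem}

\subsection{Layered Recolouring algorithm}

Set $s:=\lfloor\Delta/(2B^5)\rfloor$. We take $B_0\ge100$. Using $\Delta\ge B^7$, we then have
\begin{equation}\label{eq:params}
\frac{10\Delta}{B^6}+1\le s,\qquad 2s+\frac\Delta{B^4}+1\le\frac\sigma5,\qquad z\le\frac s2 .
\end{equation}
Moreover, $s\ge\Delta^{2/7}/4$ and $\Delta\ge B_0^7$. So $s/2\ge a_0$ if $B_0$ is large enough. The algorithm has four steps.

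\begin{enumerate}
\item \textbf{Degree reduction.} Extend $\varphi_0$ to a colouring $\varphi$ with $\unc(u)\le s$ for all $u$. Call an edge \emph{tight} if its gap under $\varphi$ is less than $\sigma$, and \emph{loose} otherwise. These labels never change afterwards. Call a vertex \emph{critical} if it lies on a tight edge.
\item \textbf{Layers.} Partition the critical vertices into layers $V_1,V_2,\dots,V_J$. The layer $V_j$ consists of the critical vertices outside $V_1,\dots,V_{j-1}$ that have at most $\sigma B^2$ tight edges to other vertices outside $V_1,\dots,V_{j-1}$.
\item \textbf{Uncolouring.} An \emph{exit} of $u\in V_j$ is an edge at $u$ that is loose, or that is tight and leads to a layer $V_i$ with $i<j$. Every critical vertex selects $s$ of its exits as in Lemma~\ref{lem:exits} below. All selected edges are uncoloured.
\item \textbf{Recolouring.} Let $F_j$ be the set of uncoloured tight edges for which the smaller layer index of the two endpoints is $j$. Colour $F_J,\dots,F_1$ in this order. Then colour the uncoloured loose edges.
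\end{enumerate}

By~\eqref{eq:av} and~\eqref{eq:params}, Lemma~\ref{lem:reduction} applies with $a=\lceil s/2\rceil$ and performs Step~1 in $O(\log B\log^*\Delta)$ rounds. Gaps do not decrease during this step. Hence the critical vertices induce components of size at most $N$ in $G^2$.

\subsection{Number of layers}

We now prove the isoperimetric inequality. It makes no assumption on how the colouring was obtained.

\begin{lemma}[Almost complementary colour sets]\label{lem:iso}
Consider a partial colouring with palette $[q]$, and let $\tau\ge1$. Let $T$ be a set of coloured edges such that, for every $uv\in T$, at most $\tau$ colours lie in both or in neither of $S(u)$ and $S(v)$. Then every non-empty vertex set $X$ spans at most $\frac\tau2|X|\log(2|X|)$ edges of $T$.
\end{lemma}

\begin{proof}
Take two copies $u^+$ and $u^-$ of every $u\in X$. Label $u^+$ with the indicator vector of $S(u)$, and $u^-$ with that of $[q]\setminus S(u)$. For each edge $uv\in T$ inside $X$, create the edges $u^+v^-$ and $u^-v^+$, both with the colour of $uv$. The new graph is properly edge-coloured. The labels of $u^+$ and $v^-$ differ exactly in the colours that lie in both or in neither of $S(u)$ and $S(v)$. So the labels at the ends of a new edge differ in at most $\tau$ coordinates, and the colour of the edge is one of them.

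Fix an order of the colours. Call a new edge \emph{early} if its own colour is the first coordinate in which the labels of its ends differ. We claim that every non-empty set $Y$ of copies spans at most $\frac12|Y|\log|Y|$ early edges.

We use induction on $|Y|$. If all labels in $Y$ are equal, then $Y$ spans no edge. Otherwise, let $c$ be the first coordinate in which they are not all equal, and split $Y$ into $Y_0$ and $Y_1$ according to this coordinate. Every early edge between $Y_0$ and $Y_1$ has colour $c$. These edges form a matching, so there are at most $\min\{|Y_0|,|Y_1|\}$ of them. The binary entropy satisfies $H(p)\ge2\min\{p,1-p\}$, and therefore
\[
\tfrac12|Y_0|\log|Y_0|+\tfrac12|Y_1|\log|Y_1|+\min\{|Y_0|,|Y_1|\}\le\tfrac12|Y|\log|Y| .
\]
This proves the claim.

For a uniformly random order, each new edge is early with probability at least $1/\tau$. If $X$ spans $t$ edges of $T$, the claim for the set of all $2|X|$ copies thus gives $2t/\tau\le|X|\log(2|X|)$.
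\end{proof}

\begin{lemma}[Number of layers]\label{lem:layers}
Step~2 assigns every critical vertex to one of $J\le1+\log_BN$ layers, and it takes $O(J)$ rounds. Every critical vertex has at most $\sigma B^2$ tight edges to its own and later layers.
\end{lemma}

\begin{proof}
Let $uv$ be tight. Under $\varphi$, fewer than $\sigma$ colours lie in both $S(u)$ and $S(v)$. By~\eqref{eq:free}, fewer than $\sigma+2s$ colours lie in neither. So Lemma~\ref{lem:iso} applies to the coloured tight edges with $\tau=4\sigma$. In addition, each vertex has at most $s\le\sigma$ uncoloured edges. Hence, on every set $X$ of at most $N$ vertices, the tight edges have average degree at most
\[
4\sigma\log(2N)+\sigma\le5\sigma\log(2N)\le\sigma B .
\]
Fewer than $|X|/B$ vertices of a non-empty such $X$ can therefore have more than $\sigma B^2$ tight edges inside $X$.

Each component of the graph of tight edges has at most $N$ vertices. We have just shown that the number of its unassigned vertices drops by a factor of more than $B$ with each layer. This bounds $J$. Each layer is found in $O(1)$ rounds, and the last claim holds by the definition of the layers.
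\end{proof}

\subsection{Selecting the exits}

An exit $uw$ of $u$ is said to \emph{point to} $w$. We must prevent too many selected exits from pointing to the same vertex.

\begin{lemma}[Balanced exits]\label{lem:exits}
In $O(1+\log_BN)$ rounds every critical vertex can select $s$ of its exits, such that at most $s$ selected tight exits and at most $\Delta/B^4+1$ selected loose exits point to any vertex.
\end{lemma}

\begin{proof}
A critical vertex $u$ lies on an edge with gap less than $\sigma$, so $\deg u>\Delta-\sigma$. By Lemma~\ref{lem:layers}, it has at least
\[
\Delta-\sigma-\sigma B^2\ge\Delta/2\ge sB^5
\]
exits. It forms $s$ disjoint \emph{bundles} of $B^5$ exits each.

Every vertex $w$ splits the bundled exits that point to it into as few \emph{groups} of size at most $B^4$ as possible, keeping tight and loose exits apart. A tight exit pointing to $w$ comes from a later layer, so there are at most $\sigma B^2$ of these. By~\eqref{eq:params}, the vertex $w$ has at most $\sigma B^2/B^4+1=10\Delta/B^6+1\le s$ tight groups. It has at most $\Delta/B^4+1$ loose groups.

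Consider the bipartite multigraph with the bundles on the left and the groups on the right, in which every bundled exit joins its bundle to its group. Left degrees equal $B^5$, and right degrees are at most $B^4$. Two bundles with a common neighbour belong to critical vertices at distance at most $2$ in $G$. So every component contains at most $Ns\le N^2$ bundles. One round on this multigraph can be simulated by one round on $G$.

Lemma~\ref{lem:hall} now gives a matching that covers all bundles. We select the exits in the matching. This selects one exit from every bundle and at most one from every group.
\end{proof}

\subsection{Colouring the layers}

\begin{lemma}[Recolouring]\label{lem:recolour}
Step~4 can be carried out in $O(J\log^*\Delta)$ rounds, and it colours all remaining edges.
\end{lemma}

\begin{proof}
We first consider the tight edges. After Step~3, every vertex has at most $3s$ uncoloured tight edges: at most $s$ were uncoloured under $\varphi$, at most $s$ are its own selected exits, and at most $s$ are selected exits pointing to it.

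Suppose that $F_J,\dots,F_{j+1}$ have been coloured, and let $e\in F_j$. Then $e$ has an endpoint $u\in V_j$. Each of the $s$ exits selected by $u$ is loose or lies in some $F_i$ with $i<j$. These exits are different from $e$, and they stay uncoloured while $F_j$ is processed. As long as $e$ is uncoloured, \eqref{eq:av} and~\eqref{eq:params} therefore give
\[
\av(e)\ge s+1-z\ge\lceil s/2\rceil .
\]
Lemma~\ref{lem:threshold} with $a=\lceil s/2\rceil$ and $c=6$ thus colours all of $F_j$ in $O(\log^*\Delta)$ rounds.

It remains to colour the loose edges. By Lemma~\ref{lem:exits} and~\eqref{eq:params}, Step~3 uncolours at most $2s+\Delta/B^4+1\le\sigma/5$ edges at each vertex. So every loose edge still has gap at least $3\sigma/5$, and this remains true as the colouring is extended. Since $z\le s\le\sigma/10$, equation~\eqref{eq:av} shows that every uncoloured loose edge has $\av(e)\ge\lceil\sigma/2\rceil$ at all times. The uncoloured degree is at most $s+\sigma/5\le\sigma/2$. Lemma~\ref{lem:threshold} with $a=\lceil\sigma/2\rceil$ colours all these edges.
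\end{proof}

\subsection{Proof of the deterministic theorems}

\begin{proof}[Proof of Theorem~\ref{thm:layered}]
Step~1 takes $O(\log B\log^*\Delta)$ rounds. By Lemmas~\ref{lem:layers}, \ref{lem:exits} and~\ref{lem:recolour}, the other steps take $O((1+\log_BN)\log^*\Delta)$ rounds and complete the colouring.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, item 2]
Let $B:=2^{\lceil\sqrt{\log n}\rceil}$. We may assume that $n$ is large, so that $B\ge\max\{B_0,5\log(2n)\}$. If $\Delta<B^7$, then $\log\Delta=O(\sqrt{\log n})$ and item~1 gives the claim. Otherwise we apply Theorem~\ref{thm:layered} with the empty colouring, $N=n$ and $z=0$. Both $\log B$ and $\log_Bn$ are $O(\sqrt{\log n})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fewer}]
For large $C$ we have $C\log n\ge\max\{B_0,5\log(2n)\}$. The first claim is then Theorem~\ref{thm:layered} with the empty colouring, $N=n$ and $z=\lfloor\Delta/B^6\rfloor$. For the second claim take $B=\lfloor\Delta^{1/7}\rfloor$, which is at least $C\log n$ for large $n$. Then $z\ge1$, and $\log B\le\log\Delta\le\log_\Delta n$ because $\Delta\le2^{\sqrt{\log n}}$. Finally, $\log_Bn=O(\log_\Delta n)$.
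\end{proof}

\section{Randomised colouring in $O(\sqrt{\log\log n}\,\log^* n)$ rounds}\label{sec:random}

In this section $q=2\Delta-1$. Every edge picks a colour from $[q]$ independently and uniformly at random, and keeps it if no adjacent edge picks the same colour. Let $\varphi_0$ be the resulting partial colouring. Call a vertex \emph{unlucky} if it lies on an edge whose gap under $\varphi_0$ is less than $\Delta/360$.

\subsection{Gaps after one colour trial}

\begin{lemma}[Unlucky vertices are rare]\label{lem:unlucky}
There is a constant $\eta>0$ such that, for sufficiently large $\Delta$, every vertex is unlucky with probability at most $e^{-\eta\Delta}$.
\end{lemma}

\begin{proof}
By a union bound, it suffices to show that a fixed edge $uv$ has gap less than $\Delta/360$ with probability $e^{-\Omega(\Delta)}$. We may assume that $u$ and $v$ have degree more than $\Delta/2$, as otherwise the gap is at least $\Delta/2$.

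First expose the picks of the at most $q$ edges at $u$ or $v$. Call a colour \emph{promising} if exactly two of these edges pick it, and these two edges are not adjacent. They then have the form $ux$ and $vy$. There are at least $(\deg u-1)(\deg v-2)\ge\Delta^2/5$ such pairs of edges. Each pair yields a promising colour with probability at least $\frac1q(1-\frac1q)^{q-1}\ge1/(2e\Delta)$, and different pairs yield different colours. So the expected number of promising colours is at least $\Delta/30$. Changing one pick changes this number by at most $2$. By McDiarmid's inequality~\cite{dp}, there are at least $\Delta/60$ promising colours except with probability $e^{-\Omega(\Delta)}$.

Condition on such an outcome and expose the remaining picks. For a promising colour $c$ with edges $ux$ and $vy$, let $I_c$ indicate that no other edge at $x$ or $y$ picks $c$. There are at most $q-1$ such edges, so $\Pr(I_c=1)\ge1/e$. If $I_c=1$, then $c\in S(u)\cap S(v)$. The indicators of the events ``edge $f$ picks colour $c$'' are negatively associated~\cite{dr}. The variables $I_c$ are non-increasing functions of disjoint subsets of them, so they are negatively associated too. Their sum has mean at least $\Delta/180$. By Lemma~\ref{lem:chernoff}, it is at least $\Delta/360$ except with probability $e^{-\Omega(\Delta)}$.
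\end{proof}

\begin{lemma}[Small unlucky components]\label{lem:shatter}
For sufficiently large $\Delta$, w.h.p.\ the unlucky vertices induce components of size at most $\lceil2\log n\rceil\Delta^6$ in $G^2$.
\end{lemma}

\begin{proof}
Whether $u$ is unlucky depends only on the picks of edges with an endpoint within distance $2$ of $u$. So these events are mutually independent for vertices at pairwise distance at least $6$.

Let $t:=\lceil2\log n\rceil$, and suppose that some component has more than $t\Delta^6$ vertices. A ball of radius $5$ contains at most $\Delta^6$ vertices. We can therefore greedily choose $t$ vertices of the component at pairwise distance at least $6$, each after the first within distance $7$ of an earlier one. They form a connected set in $G^7$, whose maximum degree is at most $\Delta^8$. By Lemmas~\ref{lem:count} and~\ref{lem:unlucky}, such a set of unlucky vertices exists with probability at most
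\[
n\,(e\Delta^8)^te^{-\eta\Delta t}\le n2^{-t}\le1/n. \qedhere
\]
\end{proof}

\subsection{Proof of the randomised theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, item 3]
We may assume that $n$ is large. Let $B:=2^{\lceil\sqrt{\log\log n}\rceil}$. We distinguish three cases.

\textbf{Case 1 $[\Delta<B^7]$:} Here $\log\Delta=O(\sqrt{\log\log n})$, and item~1 gives the claim.

\textbf{Case 2 $[\Delta\ge\max\{B^7,\,2\eta^{-1}\ln n\}]$:} By Lemma~\ref{lem:unlucky}, w.h.p.\ no vertex is unlucky. By~\eqref{eq:av}, every uncoloured edge then has $\av(e)\ge\lceil\Delta/360\rceil\ge a_0$ under every extension of $\varphi_0$. Lemma~\ref{lem:threshold} with this threshold and $c=360$ completes the colouring. Including the initial colouring, this takes $O(\log^* n)$ rounds.

\textbf{Case 3 $[B^7\le\Delta<2\eta^{-1}\ln n]$:} Let $N:=\lceil2\log n\rceil\Delta^6$. Then $\log N=O(\log\log n)$, so $B\ge\max\{B_0,5\log(2N)\}$. Moreover, $\sigma=10\Delta/B^4\le\Delta/360$, so both endpoints of every edge with gap less than $\sigma$ are unlucky. By Lemma~\ref{lem:shatter}, w.h.p.\ $\varphi_0$ satisfies the hypothesis of Theorem~\ref{thm:layered} with $z=0$. Both $\log B$ and $\log_BN$ are $O(\sqrt{\log\log n})$, which proves the claim.
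\end{proof}

\appendix
\section{Omitted proofs}\label{app:proofs}

We prove the two known results from Section~\ref{sec:prelim} in the form in which we used them. The arguments follow~\cite{pr} and~\cite{bmnsu}.

\subsection{Small degrees}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Orient every uncoloured edge towards the endpoint with the larger identifier. Each vertex gives its outgoing edges distinct numbers from $[d]$. The edges with a given number form a rooted forest. We $3$-colour the vertices of all $d$ forests in parallel, in $O(\log^* n)$ rounds~\cite{gps}.

In one forest, the edges whose head has a given colour form vertex-disjoint stars. We process these $3d$ families of stars one after another. The centre of each star colours its edges greedily in $O(1)$ rounds. This is always possible, because $\av(e)>\adj(e)$ is preserved.
\end{proof}

\subsection{Local Hall theorem}

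\begin{proof}[Proof of Lemma~\ref{lem:hall}]
Ignore isolated right vertices. For a set $X$ of left vertices, let $I(X)$ be the set of right vertices all of whose neighbours lie in $X$. Call $X$ \emph{closed} if some matching covers $X$ and uses only right vertices from $I(X)$. The empty set is closed.

Let $t:=\lfloor\log_Bm\rfloor+1$. For a left vertex $v$, let $W_v$ be the set of left vertices within distance $2t$ of $v$, and let $Z=Z_v$ be an inclusion-maximal closed subset of $W_v$. We claim that $v\in Z$.

Suppose not. Let $X_0:=\{v\}$, and let $X_{i+1}$ be the set of left vertices outside $Z$ that have a common neighbour with a vertex of $X_i$. Then $X_0\subseteq\dots\subseteq X_t\subseteq W_v\setminus Z$. Since $|X_t|\le m<B^t$, some $i<t$ satisfies $|X_{i+1}|\le B|X_i|$. By the degree conditions, $X_i$ has at least $B|X_i|\ge|X_{i+1}|$ neighbours. They all lie in $I(Z\cup X_{i+1})\setminus I(Z)$. Hence there is a non-empty set $X\subseteq W_v\setminus Z$ with
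\[
|I(Z\cup X)\setminus I(Z)|\ge|X| .
\]
Choose $X$ inclusion-minimal with this property, and let $\emptyset\ne Y\subseteq X$. A vertex of $I(Z\cup X)\setminus I(Z)$ without a neighbour in $Y$ lies in $I(Z\cup(X\setminus Y))\setminus I(Z)$. By minimality, this set has at most $|X\setminus Y|$ elements. So $Y$ has at least $|Y|$ neighbours in $I(Z\cup X)\setminus I(Z)$. By Hall's theorem, $X$ can be matched into that set. Thus $Z\cup X$ is closed, which contradicts the maximality of $Z$.

In $O(t)$ rounds, every left vertex $v$ computes $Z_v$ and a matching $M_v$ that shows it to be closed, and sends both to the members of $Z_v$. Every left vertex $x$ chooses the vertex $v$ of largest identifier with $x\in Z_v$, which exists because $x\in Z_x$. It then takes its edge in $M_v$.

Suppose that $x$ and $x'$ take the same right vertex $y$, through $v$ and $v'$ respectively. Since $y\in I(Z_v)$, we have $x'\in Z_v$, and likewise $x\in Z_{v'}$. The choice of the largest identifier gives $v=v'$, and hence $x=x'$. So the chosen edges form a matching that covers all left vertices.
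\end{proof}

\end{document}
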